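\documentclass[journal,12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{ass}[theo]{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\CV}{\mathrm{CV}}
\newcommand{\lb}{\lambda}
\newcommand{\sg}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator*{\argmin}{argmin}

\begin{document}

\title{Cross-validation without strong convexity:\\ an implicit equation approach}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study leave-one-out cross-validation for least squares with an arbitrary convex penalty, when the noise level $\sg$ is unknown. In high dimension, where the fit does not converge to the regression function, the known consistency theorems need a closed form or a strongly convex objective. They leave open the case of the LASSO with more covariates than observations. We show that noise can replace curvature. Suppose that the noise has a positive continuous density and that prediction errors are of order $\sg$. Then the leave-one-out errors consistently estimate the law of the prediction error as soon as a typical training residual is much larger than $\sg/n$. Nothing else is assumed on the dimension, the covariates or the regression function, and the underlying bound is non-asymptotic. We then settle the case of the LASSO, without any sparsity assumption, for Gaussian covariates with arbitrary correlations and for a class of non-Gaussian covariates. Over the usual range of the relaxation parameter, cross-validation is consistent for the squared loss, its minimizer is asymptotically optimal, and the jackknife prediction interval has asymptotically exact coverage given the data. The proof views a prediction as the root of a monotone scalar equation.
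\end{abstract}

\section{Introduction}

\subsection{Problem statement}

Let $z_i=(x_i,y_i)$, $i\ge 0$, be i.i.d. pairs with values in $\mathcal X\times\R$. We observ $z_1,\dots,z_n$, and $z_0$ stands for a future observation. Given a convex set $\mathcal F$ of real functions on $\mathcal X$, a convex penalty $J:\mathcal F\to\R$ and a relaxation parameter $\lb>0$, consider
\begin{equation}\label{pls}
\wh f_\lb\in\argmin_{f\in\mathcal F}\ \frac12\sum_{i=1}^n\big(y_i-f(x_i)\big)^2+\lb J(f).
\end{equation}
The LASSO \cite{Tib96} corresponds to $f(x)=x^tb$ with $b\in\R^p$ and $J=\|b\|_1$. Nuclear norm, total variation and shape-constrained regression have the same form.

Let $\wh f^{-i}_\lb$ be the estimator computed without $z_i$. The prediction risk and its leave-one-out estimate \cite{Stone} are
\[
R(\lb)=\E_0\big(y_0-\wh f_\lb(x_0)\big)^2,\qquad
\CV(\lb)=\frac1n\sum_{i=1}^n\big(y_i-\wh f^{-i}_\lb(x_i)\big)^2,
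\]
where $\E_0$ integrates over $z_0$ only. Computing $\CV$ requires neither a model nor the noise variance. We ask whether $\CV(\lb)-R(\lb)$ tends to zero, and whether minimizing $\CV$ yields the best $\lb$. The difficult regime is the one where $p$ is comparable to $n$ or larger and the excess risk does not vanish.

\subsection{Existing results in the strongly convex case}

It has long been known that cross-validation works when deleting one observation has little effect on predictions \cite{DW,KKV}, and that strong convexity gives this stability \cite{BE}. In the regime $p\asymp n$, ridge regression was treated in \cite{PWRT,PRT} through its closed form, and smooth objectives with a lower bound on the curvature in \cite{RZM}.

Non-smooth penalties came later. Zou, Auddy, Rahnama Rad and Maleki \cite{ZARM} bound the mean squared error of cross-validation by $O(1/n)$ for Gaussian covariates, provided that the penalty contains a fixed ridge term. The analyses of approximate leave-one-out formulas in \cite{AZRM,Bel25} also rely on strong convexity when $p>n$. These results apply to the elastic net but not to the LASSO.

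\subsection{Existing results for the LASSO}

The LASSO objective has flat directions when $p>n$, and the estimator is not uniformly stable \cite{XCM}. Leave-one-out tuning is risk consistent in fixed dimension \cite{HM}. Under sparsity, $K$-fold tuning gives nearly optimal rates of convergence \cite{CLC}. For i.i.d. Gaussian designs with $p\asymp n$, Miolane and Montanari \cite{MM} control $K$-fold cross-validation for fixed $K$, up to an error which decreases with $K$. Other risk estimates, based on degrees of freedom, are consistent in the Gaussian linear model \cite{Bel23}. Finally, the guarantees for the plain jackknife prediction interval in \cite{BCRT,SL} take stability as a hypothesis.

To our knowledge, the consistency of leave-one-out cross-validation for the LASSO with $p>n$ and non-vanishing excess risk has remained open, even for Gaussian covariates. Nor do we know of a stability theorem that covers all convex penalties.

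\subsection{Our contribution}

\subsubsection{The implicit equation}

Our argument resembles the treatment of an unknown variance by Chr\'etien and Darses \cite{CD}. They define $\lb$ as the root of a scalar equation along the LASSO path. They then exhibit an oracle which satisfies both this equation and the optimality conditions, and they identify it with the estimator because the equation is monotone.

We consider another scalar unknown, the response at a new point. Add the pair $(x_0,t)$ to the sample and let $\rho(t)$ be its residual. The function $\rho$ is monotone, and the prediction at $x_0$ is a root of it. The oracle is the fit which ignores one observation. It satisfies the optimality conditions of the full problem for a suitable value of the ignored response. Deleting an observation therefore amounts to moving one response, which the noise does anyway. The two approaches compare as follows.
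\[
\begin{array}{c|c}
\text{Strongly convex objective} & \text{Arbitrary convex penalty}\\ \hline
\text{Control the minimizer} & \text{Control the root of }\rho\\
\text{Deletion perturbs the gradient} & \text{Deletion moves one response}\\
\text{Curvature} & \text{Monotonicity and a noise density}\\
\text{Conditions on the covariates} & \text{Few residuals below }\sg/n
\end{array}
\]
The oracle identity is the leaving-out-one lemma of Craven and Wahba \cite{CW}, and the path in $t$ is familiar in conformal prediction \cite{Lei}. The new step is a bound on the sensitivity of the root to all the responses at once (Lemma \ref{root}).

\subsubsection{Results}

Theorem \ref{main1} holds for every convex penalty and every law of the covariates. It bounds the mean squared error of cross-validation by the probability that a training residual is of order at most $1/n$, plus a tail term. Theorem \ref{main2} gives consistency uniformly in $\lb$. Theorem \ref{main3} verifies the required conditions for the LASSO and answers the two questions above. It allows an arbitrary nonlinear regression function and non-Gaussian noise.

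\subsection{Plan of the paper}

Section \ref{sec-main} states the results and discusses their assumptions. Theorems \ref{main1}, \ref{main2} and \ref{main3} are proved in Sections \ref{sec-p1}, \ref{sec-p2} and \ref{sec-p3}. Three auxiliary lemmas are proved in the appendices.

\subsection{Notations}

The Euclidean norm and the operator norm are both written $\|\cdot\|$. The symbol $|E|$ denotes the cardinality of a finite set or the length of an interval. The submatrix of $X$ with rows in $U$ and columns in $T$ is $X_{UT}$, and $X_T$ keeps all the rows. The standard normal density is $\varphi$. The positive constants $c,C$ may change from line to line and never depend on $n$ or $p$. Events involving a supremum over $\lb$ are measured in outer probability if necessary.

\section{The cross-validation estimators}\label{sec-main}

\subsection{Definition of the estimators}

We assume that the minimum in \eqref{pls} is attained for every sample. It need not be unique. We fix any measurable rule for choosing a minimizer which ignores the order of the observations. The fit on $z_1,\dots,z_k$ is $\wh f_{k,\lb}$, and $\lb$ is omitted when it is fixed. The \emph{training residuals} and the \emph{leave-one-out errors} are
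\[
r_i(\lb)=y_i-\wh f_\lb(x_i),\qquad e_i(\lb)=y_i-\wh f^{-i}_\lb(x_i).
\]
We write $r^{(k)}$ for the vector of training residuals from $k$ observations. For a loss $\phi:\R\to\R$, set
\[
\CV_\phi(\lb)=\frac1n\sum_{i=1}^n\phi(e_i(\lb)),\qquad R_\phi(\lb)=\E_0\,\phi\big(y_0-\wh f_\lb(x_0)\big).
\]
For $\phi=\one_{(-\infty,t]}$ these two quantities are denoted by $\wh F_\lb(t)$ and $F_\lb(t)$.

\subsection{Main results}

\subsubsection{Arbitrary penalty and arbitrary covariates}

The first result asks only that the response be spread over some window.

\begin{ass}[Density condition]\label{ass1}
Given $x$, the response has a density $\pi(\cdot|x)$. There are $L>0$, $\kappa\in(0,1]$ and a measurable function $a$ such that $\pi(\cdot|x)\ge\kappa/L$ on $I(x)=[a(x),a(x)+L]$.
\end{ass}

For fixed $\lb$, put
\[
q=\max_{k\in\{n,n+1\}}\bP\Big(|r^{(k)}_1|\le \frac Ln\Big).
\]
Let $\tau$ be the largest of $\bP(y_0\notin I(x_0))$ and $\bP(\wh f_k(x_0)\notin I(x_0))$, $n-2\le k\le n$.

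\begin{theo}\label{main1}
Let $n\ge3$ and let Assumption \ref{ass1} hold. Then
\begin{equation}\label{stab}
\E\min\Big(1,\ \frac{|\wh f_n(x_0)-\wh f_{n-1}(x_0)|^2}{L^2}\Big)\le \frac{5q}{\kappa^2}+4\tau .
\end{equation}
Moreover, for every $D$-Lipschitz loss $\phi:\R\to[0,1]$,
\begin{equation}\label{mse}
\E(\CV_\phi-R_\phi)^2\le\frac1{2n}+\frac{20D^2L^2}{\kappa^2}\,q+16\,\tau .
\end{equation}
\end{theo}

In the asymptotic statements, everything may depend on $n$ except the density $g$ and the constant $K$ below.

\begin{ass}[Additive noise]\label{ass2}
We have $y=f^*(x)+\sg\xi$, where $\sg>0$ and $f^*$ are unknown, and $\xi$ is independent of $x$ with a positive continuous density $g$.
\end{ass}

\begin{coro}\label{coro}
Let Assumption \ref{ass2} hold. Suppose that $\wh f_k(x_0)-f^*(x_0)=O_\bP(\sg)$ for $n-2\le k\le n$, and that $n|r^{(k)}_1|/\sg\to\infty$ in probability for $k\in\{n,n+1\}$. Then $\sup_t|\wh F_\lb(t)-F_\lb(t)|\to0$ in probability.
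\end{coro}

To choose $\lb$ from the data we need uniformity, and we ask for larger residuals.

\begin{theo}\label{main2}
Let Assumption \ref{ass2} hold and let $\Lambda=[\lb_-,\lb_+]$ with $\lb_+/\lb_-\le K$. Suppose that
\begin{enumerate}
\item[(a)] $\E(y_0-\wh f_{k,\lb}(x_0))^2\le K\sg^2$ for $k\in\{n-1,n\}$ and $\lb\in\Lambda$;
\item[(b)] for every $\e>0$ there is $\eta>0$ such that $\bP\big(\sup_{\lb\in\Lambda}|\{i:|r_i(\lb)|\le\eta\sg\}|>\e n\big)\to0$.
\end{enumerate}
Let $\phi=\phi_0(\cdot/\sg)$, where $\phi_0$ is a fixed Lipschitz function, constant near $+\infty$ and near $-\infty$. Then, for any $\delta_n\to0$,
\[
\sup\big\{|\CV_\phi(\lb)-R_\phi(\lb')|:\ \lb,\lb'\in\Lambda,\ |\log(\lb/\lb')|\le\delta_n\big\}\to0\quad\text{in probability.}
\]
\end{theo}

\subsubsection{The LASSO}

Now $f(x)=x^tb$ with $b\in\R^p$, and $J$ is a norm with dual norm $J^*$. The minimizer is written $\wh\beta_\lb$.

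\begin{ass}[Design]\label{ass3}
One of the following holds.
\begin{enumerate}
\item[(A)] $x\sim\mathcal N(0,\Sigma)$, with $p$ arbitrary. Either $J=\|\cdot\|_1$, $\max_j\Sigma_{jj}\le1$ and $\theta=\sqrt{\log(e+p/n)}$; or $J$ is any norm and $\theta=\E J^*(x)>0$.
\item[(B)] $J=\|\cdot\|_1$, $p\le Kn$ and $\theta=1$. For all unit vectors $u$, $\E\exp((u^tx)^2/K^2)\le2$. Moreover $x=x'+x''$, where $x''$ is independent of $x'$ and has independent coordinates with densities bounded by $K$.
\end{enumerate}
\end{ass}

\begin{theo}\label{main3}
Let Assumptions \ref{ass2} and \ref{ass3} hold, with $g$ bounded, $\E\xi=0$, $\E\xi^2=1$ and $\E y^8\le K\sg^8$. Let
\[
\Lambda=\big[K^{-1}\sg\theta\sqrt n,\ K\sg\theta\sqrt n\,\big],
\]
where $K\ge1$ is arbitrary but fixed. Then:
\begin{enumerate}
\item[(i)] $\sup_{\lb\in\Lambda}\E|\CV(\lb)-R(\lb)|=o(\sg^2)$.
\item[(ii)] If $\wh\lb\in\Lambda$ minimizes $\CV$ over $\Lambda$ up to $o_\bP(\sg^2)$, then, in probability,
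\[
\frac{R(\wh\lb)}{\inf_{\lb\in\Lambda}R(\lb)}\to1\qquad\text{and}\qquad\frac{\CV(\wh\lb)}{R(\wh\lb)}\to1 .
\]
\item[(iii)] $\sup_{\lb\in\Lambda}\sup_t|\wh F_\lb(t)-F_\lb(t)|\to0$ in probability.
\item[(iv)] Under Design (A), if $f^*(x)=x^t\beta$ and $\xi$ is Gaussian, then for $n$ large
\[
\sup_{\lb\in\Lambda}\E(\CV(\lb)-R(\lb))^2\le C\sg^4\,\frac{(\log n)^{7/2}}{n},
\]
where $C$ depends only on $K$.
\end{enumerate}
\end{theo}

\subsection{Important comments}

\subsubsection{About $q$}

Up to the shift from $n$ to $n+1$, $nq$ is the expected number of observations which the estimator fits to within $L/n$. This count is read off a single fit. Suppose that the responses and the functions of $\mathcal F$ take their values in the windows, so that $\tau=0$. If the training residual has a density bounded by $C/L$, then \eqref{mse} is of order $1/n$, as it would be for a predictor chosen in advance.

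The condition of Corollary \ref{coro} is mild. For the LASSO with design matrix $X$, optimality gives $\|r\|\ge\min(\|y\|,\lb/\max_j\|X_j\|)$. In the Gaussian linear model $r$ is spherically symmetric. If $\Sigma_{jj}\le1$ and $\log p\le n$, the condition on the residuals therefore holds as soon as $\lb/\sg\to\infty$. The usual choices of $\lb/\sg$ are at least of order $\sqrt n$.

\subsubsection{About the need for the two hypotheses}

Convexity alone is not enough. Let $x$ be uniform on $[0,1]$ and independent of $y$.

First let $y$ be standard normal, $J=0$, and $\mathcal F$ the set of all measurable functions. Then $q=1$. One admissible minimizer equals $\prod_i\mathrm{sign}(y_i)$ outside the sample points. For it $R=2$, while $\CV$ is close to one of the two values $2\pm2\E|y|$.

Next let $y$ be a random sign, $\lb=1$ and $J(f)=\frac12\sum_x(|f(x)|-\frac14)_+$, on the set of measurable $f$ where this sum is finite. All residuals equal $\pm\frac12$, but $y$ has no density. One admissible minimizer equals $\frac14\prod_iy_i$ outside the sample points. For it $R=17/16$, while $\CV\in\{9/16,25/16\}$.

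\subsubsection{About data-driven parameters}

Theorem \ref{main3}(iii) applies to any random $\wh\lb\in\Lambda$. This includes $\wh\lb$ of part (ii), and the self-tuned parameters of \cite{CD} whenever they fall in $\Lambda$. Since $F_\lb$ is continuous, the jackknife interval
\[
x_0^t\wh\beta_{\wh\lb}+\big[\wh F_{\wh\lb}^{-1}(\alpha/2),\ \wh F_{\wh\lb}^{-1}(1-\alpha/2)\big]
\]
then covers $y_0$ with a conditional probability, given the data, which tends to $1-\alpha$. The moment assumption gives $\|y\|\asymp\sg\sqrt n$ with high probability, so a search range can be set without knowing $\sg$.

\subsubsection{What is not covered}

Our results say nothing about interpolating estimators such as Basis Pursuit, or about discrete responses. We do not know whether the level $\sg/n$ in Corollary \ref{coro} can be lowered. The logarithm in Theorem \ref{main3}(iv) comes from a truncation and may be unnecessary.

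\section{Proof of Theorem \ref{main1}}\label{sec-p1}

We first express a prediction as a root. We then bracket this root by two Lipschitz functions of the responses, and bound their gradients.

\subsection{The implicit equation and the oracle}

The following properties are standard consequences of convexity, going back to Moreau \cite{Mor}. Appendix \ref{appA} contains a proof.

\begin{lemm}\label{resid}
Fix the covariates. The residual vector $r=r(y,\lb)$ does not depend on the choice of the minimizer, and:
\begin{enumerate}
\item[(i)] $\|r(y,\lb)-r(y',\lb)\|^2\le\la r(y,\lb)-r(y',\lb),\,y-y'\ra$;
\item[(ii)] $\sum_j(\partial r_i/\partial y_j)^2\le\partial r_i/\partial y_i$ for every $i$ and almost every $y$;
\item[(iii)] $\|r(y,\lb')-r(y,\lb)\|\le|1-\lb'/\lb|\,\|r(y,\lb)\|$.
\end{enumerate}
\end{lemm}

Part (iii) contains the monotonicity of $\lb/\|r\|$ used in \cite{CD}. The oracle is given by the next lemma \cite{CW}.

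\begin{lemm}\label{oracle}
If $f$ is a minimizer for a sample $S$, then it is also a minimizer for $S$ augmented by $(x,f(x))$, for any $x$.
\end{lemm}
\begin{proof}
The added term is nonnegative and vanishes at $f$.
\end{proof}

Fix $x_0,\dots,x_N$ and write $y=(y_1,\dots,y_N)$. Let $\rho(t,y)$ be the residual of $(x_0,t)$ in the sample made of this pair and of $(x_i,y_i)_{1\le i\le N}$. By Lemma \ref{resid}(i), $\rho$ is $1$-Lipschitz, and it is nondecreasing in $t$. By Lemma \ref{oracle}, every minimizer $f$ for $(x_i,y_i)_{1\le i\le N}$ satisfies
\begin{equation}\label{implicit}
\rho\big(f(x_0),y\big)=0 .
\end{equation}

\subsection{Study of the root}

Let $\eta>0$ and $I=I(x_0)$. Define the ramps $\psi^+(s)=\min(1,(1-s/\eta)_+)$ and $\psi^-(s)=\psi^+(s+\eta)$, and set
\begin{equation}\label{brackets}
m^\pm(y)=a(x_0)+\int_I\psi^\pm(\rho(t,y))\,dt,\qquad
\ell(y)=\big|\{t\in I:\ |\rho(t,y)|\le\eta\}\big| .
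\end{equation}
The functions $m^\pm$ are Lipschitz in $y$.

\begin{lemm}\label{root}
The projection onto $I$ of any root of $\rho(\cdot,y)$ lies in $[m^-(y),m^+(y)]$, and $m^+-m^-\le\ell$. For almost every $y$,
\begin{equation}\label{grad}
\|\nabla m^+(y)\|^2+\|\nabla m^-(y)\|^2\le\ell(y)/\eta .
\end{equation}
\end{lemm}

\begin{proof}
To the left of a root we have $\rho\le0$, hence $\psi^+(\rho)=1$. To the right we have $\rho\ge0$, hence $\psi^-(\rho)=0$. This gives the bracket. The inequality $m^+-m^-\le\ell$ follows from $(\psi^+-\psi^-)(s)=(1-|s|/\eta)_+$.

Let $E^\pm=\{t\in I:\ 0<\pm\rho(t,y)<\eta\}$. These sets are disjoint intervals, and $\int_{E^\pm}\partial_t\rho\,dt\le\eta$. Lemma \ref{resid}(ii) gives $\|\nabla_y\rho\|^2\le\partial_t\rho$ almost everywhere. By the chain rule for Lipschitz functions and the Cauchy--Schwarz inequality, for almost every $y$,
\[
\|\nabla m^\pm\|^2\le\Big(\frac1\eta\int_{E^\pm}\sqrt{\partial_t\rho}\,dt\Big)^2
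\le\frac{|E^\pm|}{\eta^2}\int_{E^\pm}\partial_t\rho\,dt\le\frac{|E^\pm|}\eta .
\]
Finally $|E^+|+|E^-|\le\ell$.
\end{proof}

\subsection{Deleting one observation}

Let $\mathcal G_N$ be the event that $y_N$ and $\wh f_{N-1}(x_N)$ belong to $I(x_N)$, and that $\wh f_N(x_0)$ and $\wh f_{N-1}(x_0)$ belong to $I(x_0)$. Put
\[
w_i=\one\{y_i\in I(x_i)\}\big/\pi(y_i|x_i),
\]
so that multiplying by $w_i$ turns the expectation over $y_i$ into the Lebesgue integral over $I(x_i)$. In particular
\begin{equation}\label{ell}
\E\ell=\E\big[w_0\,\one\{|\rho(y_0,y)|\le\eta\}\big].
\end{equation}
Here $\rho(y_0,y)$ is a training residual in an i.i.d. sample of size $N+1$.

\begin{prop}\label{key}
For every $\eta>0$,
\[
\E\big[(\wh f_N(x_0)-\wh f_{N-1}(x_0))^2\,\one_{\mathcal G_N}\big]\le2L\,\E\ell+2L\sum_\pm\E\big[w_N\,(\partial_Nm^\pm)^2\big].
\]
\end{prop}

\begin{proof}
Let $y'$ be obtained from $y$ by replacing $y_N$ with $\wh f_{N-1}(x_N)$. By Lemma \ref{oracle}, $\wh f_{N-1}$ is a minimizer for the responses $y'$. Thus, by \eqref{implicit} and Lemma \ref{root}, on $\mathcal G_N$,
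\[
\wh f_N(x_0)\in[m^-(y),m^+(y)],\qquad \wh f_{N-1}(x_0)\in[m^-(y'),m^+(y')].
\]
It follows that
\[
|\wh f_N(x_0)-\wh f_{N-1}(x_0)|\le\ell(y)+\max_\pm|m^\pm(y)-m^\pm(y')| .
\]
On $\mathcal G_N$ both $y_N$ and $y'_N$ lie in $I(x_N)$, so
\[
|m^\pm(y)-m^\pm(y')|^2\le L\int_{I(x_N)}\big(\partial_Nm^\pm(y_1,\dots,y_{N-1},s)\big)^2ds .
\]
Square the previous inequality, use $\ell^2\le L\ell$, and take expectations.
\end{proof}

\subsection{Last step of the proof}

We use a classical covariance bound; see \cite{DW,KKV} and Appendix \ref{appB}. Let $S_k=(z_1,\dots,z_k)$. For a square integrable statistic $h(z;S)$ which is symmetric in $S$, write
\[
\CV[h]=\frac1n\sum_{i=1}^nh(z_i;S_n\setminus z_i),\qquad R[h]=\E_0h(z_0;S_n),\qquad
\Delta_N=\E\big(h(z_0;S_N)-h(z_0;S_{N-1})\big)^2 .
\]

\begin{lemm}\label{cvlem}
$\displaystyle\E(\CV[h]-R[h])^2\le\frac2n\mathrm{Var}\,h(z_0;S_{n-1})+2\Delta_{n-1}+2\Delta_n$.
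\end{lemm}

Take $\eta=L/n$ and $N\in\{n-1,n\}$. Since $w_i\le L/\kappa$, \eqref{ell} gives $\E\ell\le Lq/\kappa$. The $N$ observations are exchangeable, so \eqref{grad} gives
\[
\sum_\pm\E\big[w_N(\partial_Nm^\pm)^2\big]\le\frac L{\kappa N}\sum_\pm\E\|\nabla m^\pm\|^2\le\frac{n}{\kappa N}\,\E\ell\le\frac{3Lq}{2\kappa^2}.
\]
The right-hand side of Proposition \ref{key} is therefore at most $5L^2q/\kappa^2$. Since $\bP(\mathcal G_N^c)\le4\tau$, this proves \eqref{stab}. For $h(z;S)=\phi(y-\wh f_S(x))$ we obtain $\Delta_N\le5D^2L^2q/\kappa^2+4\tau$ and $\mathrm{Var}\,h\le1/4$. Lemma \ref{cvlem} yields \eqref{mse}. \qed

\begin{proof}[Proof of Corollary \ref{coro}]
Rescale so that $\sg=1$. Take $I(x)=f^*(x)+[-L/2,L/2]$ and $\kappa=L\min_{[-L/2,L/2]}g$. For fixed $L$ we have $q\to0$, and $\limsup_n\tau\to0$ as $L\to\infty$. Hence $\CV_\phi-R_\phi\to0$ in probability for each bounded Lipschitz $\phi$.

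The function $F_\lb$ is a mixture of translates of the distribution function of $\xi$, so it has the same modulus of continuity. Its mass outside a large fixed interval is small in probability. Approximate the indicators of finitely many half-lines from above and from below by Lipschitz functions, and use the monotonicity of $\wh F_\lb$ and $F_\lb$.
\end{proof}

\section{Proof of Theorem \ref{main2}}\label{sec-p2}

Rescale so that $\sg=1$. Let $\phi$ be $D$-Lipschitz, and constant on $(-\infty,-M]$ and on $[M,\infty)$. Fix $L>2M$ and $\eta>0$, and take $I(x)$ and $\kappa$ as in the last proof. In this section $C$ may depend on $L,\eta,\phi,g$ and $K$.

\subsection{Three smoothed statistics}

For a sample $S$, let $\rho_{S,\lb}(x,t)$ be the residual of $(x,t)$ when this pair is added to $S$, and define $m^\pm$ from it by \eqref{brackets}. At $z=(x,y)$, consider the bounded statistics
\[
h_1=\phi(y-m^-),\qquad h_2=m^+-m^-,\qquad h_3=\big(1-|\rho_{S,\lb}(x,y)|/\eta\big)_+ .
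\]
If $\rho$ is replaced by another curve $\rho'$, each $h_j$ changes by at most
\[
C\,|\rho-\rho'|(x,y)+C\int_{I(x)}|\rho-\rho'|(x,t)\,dt .
\]
By the density condition, the $L^2$ norm of this change at $z_0$ is at most $C$ times the $L^2$ norm of $(\rho-\rho')(z_0)$. We apply this twice.

\emph{Deleting an observation.} Let $N\in\{n-1,n\}$ and consider the sample $z_0,\dots,z_N$. By Lemma \ref{oracle}, deleting $z_N$ has the same effect on the other residuals as moving $y_N$ by its leave-one-out error. By Lemma \ref{resid}(i) and hypothesis (a), the squared changes of these $N$ residuals have total expectation at most $K$. They are exchangeable, so
\[
\E\big(\rho_{S_N,\lb}(z_0)-\rho_{S_{N-1},\lb}(z_0)\big)^2\le K/N .
\]
Lemma \ref{cvlem} gives $\E(\CV[h_j](\lb)-R[h_j](\lb))^2\le C/n$ for each $\lb\in\Lambda$.

\emph{Moving $\lb$.} By \eqref{implicit} and the Lipschitz property, $|\rho_{S_N,\lb}(z_0)|\le|y_0-\wh f_{N,\lb}(x_0)|$. Lemma \ref{resid}(iii), exchangeability and (a) then give
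\[
\E\big(\rho_{S_N,\lb}(z_0)-\rho_{S_N,\lb'}(z_0)\big)^2\le K(1-\lb'/\lb)^2 .
\]
So $\CV[h_j]$ and $R[h_j]$ are continuous processes whose increments have $L^2$ norm at most $C|\log(\lb/\lb')|$.

\subsection{Uniform convergence}

Split $\Lambda$ into $O(1/\delta)$ cells of logarithmic length at most $\delta$. By dyadic chaining, the oscillation of either process on one cell has $L^2$ norm at most $C\sum_{k\ge0}2^{k/2}\delta2^{-k}\le C\delta$. The largest oscillation over all cells thus has $L^2$ norm at most $C\sqrt\delta$. Combining this with the pointwise bound, we obtain for $j=1,2,3$
\begin{equation}\label{unif}
\sup_{|\log(\lb/\lb')|\le\delta_n}\big|\CV[h_j](\lb)-R[h_j](\lb')\big|\to0\quad\text{in probability.}
\end{equation}

\subsection{Last step of the proof}

Given $\e>0$, choose $\eta$ as in (b). Since $\CV[h_3](\lb)=n^{-1}\sum_i(1-|r_i(\lb)|/\eta)_+$, we have $\sup_\lb\CV[h_3]\le\e+o_\bP(1)$. The density condition gives $R[h_2]\le(L/\kappa)R[h_3]$. Applying \eqref{unif} to $h_3$ and then to $h_2$, we find that $R[h_2]$ and $\CV[h_2]$ are at most $L\e/\kappa+o_\bP(1)$, uniformly in $\lb$.

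If $|\xi|\le L/2-M$, projecting a prediction onto $I(x)$ does not change its loss. By Lemma \ref{root}, this loss then differs from $h_1$ by at most $Dh_2$. With \eqref{unif} for $h_1$, the supremum in Theorem \ref{main2} is at most
\[
2DL\e/\kappa+4\|\phi\|_\infty\,\bP(|\xi|>L/2-M)+o_\bP(1).
\]
Choose $L$ large and then $\e$ small. \qed

\section{Proof of Theorem \ref{main3}}\label{sec-p3}

Take $\sg=1$ and $n$ large. Let $X$ be the design matrix and $y,\xi$ the vectors of responses and errors, for a sample size between $n-2$ and $n+1$. Put $|b|_x=(\E|x^tb|^3)^{1/3}$. The main task is to check hypotheses (a) and (b) of Theorem \ref{main2}.

\subsection{Bounds on the design}

The following lemma is proved in Appendix \ref{appC}.

\begin{lemm}\label{design}
\begin{enumerate}
\item[(i)] For all $b$, $|b|_x\le Cn\theta J(b)$. With probability at least $1-Ce^{-cn}$, for all $b$,
\[
|b|_x\le C\big(\|Xb\|+\theta J(b)\big)/\sqrt n .
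\]
\item[(ii)] Under Design (A), for each $\e>0$ there is $A_\e$ such that, with probability at least $1-e^{-\e n}$, for all $b$,
\[
\la\xi,Xb\ra\le\|\xi\|\big(A_\e\theta J(b)+3\sqrt{\e n}\,|b|_x\big).
\]
\item[(iii)] Under Design (B), for each $\e,C_0>0$ there is $\delta>0$ such that the following hold with probability at least $1-3e^{-n}$. First, $\|X\|\le C\sqrt n$. Second, for all sets $U$ of rows and $T$ of columns,
\begin{align}
\|X_{UT}b\|&\ge\delta\sqrt n\,\|b\| &&\text{if } |U|\ge|T|+\e n,\ b\in\R^T,\label{tall}\\
\|X_{UT}^tu-s\|&\ge\delta\sqrt n &&\text{if } |T|\ge|U|+\e n,\ s\in\{-1,1\}^T,\ \|u\|\le C_0.\label{wide}
\end{align}
\end{enumerate}
\end{lemm}

\subsection{Bounds on the risk}

Minimizing along the ray through $\wh\beta_\lb$ gives $\lb J(\wh\beta_\lb)=\la r,X\wh\beta_\lb\ra\ge0$. Hence $\|r\|$ and $\|X\wh\beta_\lb\|$ are at most $\|y\|$, and
\begin{equation}\label{pen}
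\theta J(\wh\beta_\lb)\le K\|r\|\,\|y\|/\sqrt n\qquad(\lb\in\Lambda).
\end{equation}
Let $W=\sup_{\lb\in\Lambda}|\wh\beta_\lb|_x$. By Lemma \ref{design}(i), we always have $W\le C\sqrt n\|y\|^2$, and
\begin{equation}\label{W}
W\le C(1+\|y\|^2/n)\quad\text{with probability at least }1-Ce^{-cn}.
\end{equation}
Use H\"older's inequality and $\E y^8\le K$ on the exceptional event. This gives $\E W^3\le C$, and therefore
\begin{equation}\label{third}
\E\,\sup_{\lb\in\Lambda}\E_0|y_0-x_0^t\wh\beta_\lb|^3\le C .
\end{equation}
In particular (a) holds.

\subsection{Bounds on the residuals}

We claim that for every $\e\in(0,1)$ there is $\eta>0$ such that
\begin{equation}\label{claim}
\sup_{\lb\in\Lambda}\bP\big(|\{i:\ |r_i(\lb)|\le\eta\}|\ge\e n\big)\to0 .
\end{equation}
This implies (b). Indeed, $\|y\|\le C\sqrt n$ with probability tending to one. On this event, Lemma \ref{resid}(iii) provides a fixed grid of bounded size such that each $r(\lb)$ is within $\eta\sqrt{\e n}/2$ of the residual vector at a grid point. These two vectors differ by more than $\eta/2$ in at most $\e n$ coordinates. So (b) holds with $(2\e,\eta/2)$.

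\subsubsection{Design (A)}

With probability tending to one, $\|y\|\le C\sqrt n$, $\|\xi\|\le2\sqrt n$, $\la\xi,y\ra\ge n/2$ and $W\le C$. Then Lemma \ref{design}(ii), applied with $\e'$, and \eqref{pen} give
\[
\frac n2\le\la\xi,r\ra+\la\xi,X\wh\beta_\lb\ra\le2\sqrt n\,\big((1+CA_{\e'})\|r\|+C\sqrt{\e'n}\big).
\]
For $\e'$ small enough we obtain a constant $c_1>0$ such that, with probability tending to one,
\begin{equation}\label{lowr}
\|r(\lb)\|\ge c_1\sqrt n\quad\text{for all }\lb\in\Lambda .
\end{equation}

It remains to show that $r$ is spread out. Let $\mathbb Q$ be the law under which $X$ is unchanged and $y\sim\mathcal N(0,\mathrm{Id})$ is independent of $X$. An orthogonal map $(X,y)\mapsto(OX,Oy)$ preserves $\mathbb Q$ and sends $r$ to $Or$. Under $\mathbb Q$, the direction of $r$ is thus independent of $\|r\|$ and distributed as $G/\|G\|$, with $G$ standard normal in $\R^n$.

Let $\mathcal A$ be the event that $\|r\|\ge c_1\sqrt n$ and at least $\e n$ coordinates satisfy $|r_i|\le\eta$. It forces either $\|G\|^2\ge n/\eta$, or $|G_i|\le\sqrt\eta/c_1$ for $\e n$ indices. For $\eta\le c_1^2$ this gives
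\[
\mathbb Q(\mathcal A)\le2^{n/2}e^{-n/(4\eta)}+2^n(\sqrt\eta/c_1)^{\e n}.
\]
On $\{\|y\|\le C\sqrt n\}$ we have $d\bP/d\mathbb Q\le(\sqrt{2\pi}\|g\|_\infty)^ne^{\|y\|^2/2}\le e^{Cn}$. Taking $\eta$ small proves \eqref{claim}.

\subsubsection{Design (B)}

Here we fix the support and the signs, as in the oracle of \cite{CD}, and take a union bound. Some LASSO solution has linearly independent active columns \cite{Tib13}. Let $T$ be its support and $s$ its sign vector. The optimality condition $X_T^tr=\lb s$ gives
\begin{equation}\label{formula}
r=P_T^\perp y+\lb X_T(X_T^tX_T)^{-1}s,
\end{equation}
where $P_T^\perp$ projects onto the orthogonal complement of the range of $X_T$. We work on the event $\|y\|\le C\sqrt n$, where $\|r\|/\lb\le C_0$, and on the event of Lemma \ref{design}(iii) for $\e/4$. Suppose that $|r_i|\le\eta$ on a set $U$ with $|U|\ge\e n$.

If $|T|\ge n-\e n/2$, take $u=r_{U^c}/\lb$. Then
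\[
\|X_{U^cT}^tu-s\|\le\|X\|\,\|r_U\|/\lb\le C\eta\sqrt n .
\]
This contradicts \eqref{wide} when $\eta$ is small.

Otherwise choose $V\subset U$ with $|V|=\lfloor\e n/4\rfloor$. Now regard $(T,s,V)$ as fixed, and condition on $X$ and $\xi_{V^c}$. The coordinates in $V$ of the right-hand side of \eqref{formula} are an affine function of $\xi_V$. By the Woodbury identity its linear part is
\[
(P_T^\perp)_{VV}=\big(\mathrm{Id}+X_{VT}(X_{V^cT}^tX_{V^cT})^{-1}X_{VT}^t\big)^{-1}.
\]
By \eqref{tall} and $\|X\|\le C\sqrt n$, the eigenvalues of this matrix are at least some $c_\e>0$. So these coordinates all lie in $[-\eta,\eta]$ with probability at most $(2\eta\|g\|_\infty/c_\e)^{|V|}$. There are at most $3^p2^n$ triples $(T,s,V)$, and $p\le Kn$. A small $\eta$ proves \eqref{claim}.

\subsection{Last step of the proof}

Theorem \ref{main2} now applies. By \eqref{third} the laws $F_\lb$ are tight in probability, uniformly in $\lb$. The argument of Corollary \ref{coro} then proves (iii).

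Let $\phi_M(t)=\min(t^2,M)$, so that $0\le t^2-\phi_M(t)\le|t|^3/\sqrt M$. By \eqref{third},
\[
\E|\CV(\lb)-R(\lb)|\le\E|\CV_{\phi_M}(\lb)-R_{\phi_M}(\lb)|+C/\sqrt M .
\]
Letting $n\to\infty$ and then $M\to\infty$ proves (i).

The same inequality gives $\E\sup_\lb(R-R_{\phi_M})\le C/\sqrt M$. Since $\CV\ge\CV_{\phi_M}$, Theorem \ref{main2} implies
\begin{equation}\label{onesided}
\sup_{\lb\in\Lambda}\big(R(\lb)-\CV(\lb)\big)\le o_\bP(1).
\end{equation}
It also implies that $|R(\lb)-R(\lb')|\to0$ in probability, uniformly over $|\log(\lb/\lb')|\le\delta_n$. Let $\e_n$ be the supremum in (i), and take a grid of logarithmic mesh $\delta_n=\sqrt{\e_n}+1/n$. On this grid, $\E\max|\CV-R|\le C\e_n/\delta_n\to0$. Hence $\inf_\Lambda\CV\le\inf_\Lambda R+o_\bP(1)$. With \eqref{onesided},
\[
\inf_\Lambda R\le R(\wh\lb)\le\CV(\wh\lb)+o_\bP(1)\le\inf_\Lambda R+o_\bP(1).
\]
Since $R\ge1$, this proves (ii).

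\subsection{Epilogue: the rate in the Gaussian linear model}

We prove (iv). The Gaussian density is very small at the ends of a long window, so the bound $w_i\le L/\kappa$ is too crude here. Rotation invariance replaces it.

In this model the events used for \eqref{lowr}, and $W\le C$, have probability at least $1-Ce^{-cn}$. All moments of $W$, and hence of the prediction errors, are bounded. Take $I(x)=x^t\beta+[-L/2,L/2]$ with $L=C\sqrt{\log n}$ large enough that $\tau\le n^{-2}$. Then $w_i=\one\{|\xi_i|\le L/2\}/\varphi(\xi_i)\le n^C$.

Let $(v,\xi)$ be a pair of random vectors in $\R^k$, $n-1\le k\le n+1$, whose law is invariant under simultaneous rotations. Let $\mathcal H$ be their Gram matrix, and put $\omega^2=\|\xi\|^2/(k-4)$. We claim that on the event $|\omega^2-1|\le L^{-2}$,
\begin{equation}\label{sphere}
\E\big[w_i\one\{|v_i|\le\eta\}\,\big|\,\mathcal H\big]\le\frac{CL\eta\sqrt k}{\|v\|},\qquad
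\E\big[w_iv_i^2\,\big|\,\mathcal H\big]\le\frac{CL^3\|v\|^2}k .
\end{equation}
Given $\mathcal H$, the pair $(v_i,\xi_i)$ has the law of $(\la u,v\ra,\la u,\xi\ra)$, with the two vectors fixed and $u$ uniform on the unit sphere. The projection of $u$ on a plane has density $\frac{k-2}{2\pi}(1-\|\cdot\|^2)_+^{(k-4)/2}$. This is at most three times the density of $\mathcal N(0,\mathrm{Id}_2/(k-4))$. Under the latter law, $\xi_i\sim\mathcal N(0,\omega^2)$ and $v_i=\alpha\xi_i+\gamma G$, where $G$ is an independent standard normal, $\gamma\ge0$ and $\alpha^2\omega^2+\gamma^2=\|v\|^2/(k-4)$. On $[-L/2,L/2]$ the density of $\mathcal N(0,\omega^2)$ is at most $C\varphi$. Thus for any $\Psi\ge0$,
\[
\E[w_i\Psi(v_i)\,|\,\mathcal H]\le C\int_{-L/2}^{L/2}\E\,\Psi(\alpha t+\gamma G)\,dt .
\]
For $\Psi=\one_{[-\eta,\eta]}$ this is at most $C\min(\eta/|\alpha|,L\eta/\gamma)$. For $\Psi(t)=t^2$ it is at most $CL^3(\alpha^2+\gamma^2)$. This proves \eqref{sphere}.

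Now take $\eta=L/n$ and $N\in\{n-1,n\}$. The event $|\omega^2-1|>L^{-2}$ and the failure of \eqref{lowr} have probability at most $Ce^{-cn/L^4}$. Their contributions below are negligible, because $w_i\le n^C$ and $\|\nabla m^\pm\|^2\le L/\eta$.

Apply \eqref{sphere} first to the residual vector of $z_0,\dots,z_N$. With \eqref{ell} and \eqref{lowr} it gives $\E\ell\le CL^2/n$. Apply it next to $v=\nabla m^\pm$ and the errors $\xi_1,\dots,\xi_N$. This is legitimate because $m^\pm$ is unchanged by $(X,y)\mapsto(OX,Oy)$, so its gradient is sent to $O\nabla m^\pm$. With \eqref{grad} we get
\[
\sum_\pm\E\big[w_N(\partial_Nm^\pm)^2\big]\le\frac{CL^3}n\cdot\frac{\E\ell}\eta+\frac Cn\le\frac{CL^4}n .
\]
The right-hand side of Proposition \ref{key} is thus at most $CL^5/n$.

On $\mathcal G_N\cap\{y_0\in I(x_0)\}$ the squared loss is $2L$-Lipschitz. The complement has probability at most $5n^{-2}$, and contributes at most $C/n$ by the Cauchy--Schwarz inequality. Hence $\Delta_N\le CL^7/n$ for the squared loss, and Lemma \ref{cvlem} proves (iv). \qed

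\appendices

\section{Proof of Lemma \ref{resid}}\label{appA}

Let $f$ be a minimizer for $(y,\lb)$, with residual vector $r$, and let $f'\in\mathcal F$. Comparing $f$ with $f+t(f'-f)$ as $t\downarrow0$ gives
\[
\sum_ir_i\big(f'(x_i)-f(x_i)\big)\le\lb\big(J(f')-J(f)\big).
\]
Let $f'$ be a minimizer for $(y',\lb')$, with residual vector $r'$. Divide by $\lb$ and add the symmetric inequality:
\[
\la r/\lb-r'/\lb',\ (y-y')-(r-r')\ra\ge0 .
\]
For $\lb=\lb'$ this is (i), and it shows that $r$ is unique. For $y=y'$ it reads $\|r'-r\|^2\le(\lb'/\lb-1)\la r,r'-r\ra$, which gives (iii).

The optimal value $\Phi(y)$ is convex, being the partial minimum of a jointly convex function. It satisfies $\Phi(y')\le\Phi(y)+\la r,y'-y\ra+\frac12\|y'-y\|^2$. So $\Phi$ is differentiable and $\nabla\Phi=r$. As $r$ is Lipschitz, its Jacobian $H$ exists and is symmetric almost everywhere. By (i), $\|Hv\|^2\le\la Hv,v\ra$ for all $v$. Taking for $v$ the $i$th basis vector gives (ii). \qed

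\section{Proof of Lemma \ref{cvlem}}\label{appB}

Write $R_{-i}=\E_0h(z_0;S_n\setminus z_i)$ and $u_i=h(z_i;S_n\setminus z_i)-R_{-i}$. Define $u_1'$ as $u_1$ but with $z_2$ deleted from the sample, and $u_2'$ as $u_2$ with $z_1$ deleted.

Both $u_i$ and $u_i'$ have mean zero in $z_i$. Moreover $u_1'$ does not involve $z_2$, and $u_2'$ does not involve $z_1$. Therefore
\[
\E u_1u_2=\E(u_1-u_1')(u_2-u_2')\le\E(u_1-u_1')^2\le\Delta_{n-1}.
\]
It follows that $\E(n^{-1}\sum_iu_i)^2\le n^{-1}\mathrm{Var}\,h(z_0;S_{n-1})+\Delta_{n-1}$. By Jensen's inequality, $\E(n^{-1}\sum_iR_{-i}-R[h])^2\le\Delta_n$. The two bounds give the lemma. \qed

\section{Proof of Lemma \ref{design}}\label{appC}

In all cases $\E J^*(x)\le Cn\theta$; for the $\ell_1$ norm this is the bound $\E\|x\|_\infty\le C\sqrt{\log(2p)}$. Under (A), $|b|_x\le C\,\E|x^tb|\le Cn\theta J(b)$. Under (B), $|b|_x\le C\|b\|\le CJ(b)$. This proves the first assertion of (i).

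\subsection{Design (A)}

For each $\e>0$ there is $A_\e$ such that $\bP(J^*(x)\le A_\e\theta)\ge e^{-\e n}$ for large $n$. When $\theta=\E J^*(x)$, this is Markov's inequality. For the LASSO, use \v{S}id\'ak's inequality \cite{Sid}: a centered Gaussian vector satisfies $\bP(\|x\|_\infty\le t)\ge\prod_j\bP(|x_{(j)}|\le t)$, where $x_{(j)}$ are its coordinates. For $A\ge2$ it gives
\[
\bP(\|x\|_\infty\le A\theta)\ge\big(1-(e+p/n)^{-A^2/2}\big)^p\ge\exp\big(-2ne^{1-A^2/2}\big).
\]
Let $G$ be standard normal in $\R^p$, and let $d(G)$ be its distance to $\{v:J^*(\Sigma^{1/2}v)\le A_\e\theta\}$. Gaussian concentration gives $e^{-\e n}\le\bP(d=0)\le e^{-(\E d)^2/2}$. So $\E d\le\sqrt{2\e n}$, and $d\le2\sqrt{2\e n}$ with probability at least $1-e^{-\e n}$. For all $b$,
\begin{equation}\label{width}
\la G,\Sigma^{1/2}b\ra\le A_\e\theta J(b)+d(G)\,\|\Sigma^{1/2}b\| .
\end{equation}
Write $X=Z\Sigma^{1/2}$, where $Z$ has $k$ rows and i.i.d. standard normal entries. Taking $G=Z^t\xi/\|\xi\|$ in \eqref{width} proves (ii).

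For (i) we use Gordon's theorem \cite{Gor}: if $V$ is a subset of the unit sphere, then with probability at least $1-e^{-t^2/2}$,
\[
\inf_{v\in V}\|Zv\|\ge\sqrt{k-1}-\E\sup_{v\in V}\la G,v\ra-t .
\]
Take $\e=1/50$, $t=\sqrt n/5$, and let $V$ consist of the unit vectors $\Sigma^{1/2}b$ with $A_\e\theta J(b)\le\sqrt n/5$. By \eqref{width} the expectation is at most $2\sqrt n/5$, so the infimum is at least $\sqrt n/5$. By homogeneity, $\|\Sigma^{1/2}b\|\le5(\|Xb\|+A_\e\theta J(b))/\sqrt n$ for all $b$. Since $|b|_x\le C\|\Sigma^{1/2}b\|$, this is (i).

\subsection{Design (B)}

The argument is a net argument of the kind used for no-gaps delocalization in \cite{RV16}. For a unit vector $u$, $\bP(\|Xu\|^2\ge tK^2n)\le2^{n+1}e^{-tn}$. A $\frac12$-net of the sphere then gives $\|X\|\le C\sqrt n$ with probability at least $1-e^{-n}$. We work on this event.

We use the following result \cite{RV15}. If independent variables have densities bounded by $K$, then any linear combination of them with coefficients of unit Euclidean norm has density bounded by $\sqrt2K$. Condition on the vectors $x_i'$. For fixed unit $b$, the coordinates of $X_{UT}b$ are then independent with densities at most $\sqrt2K$. The same holds for $X_{UT}^tu$, for fixed unit $u$. Recall also that a Euclidean ball of radius $\sqrt n$ has volume at most $e^{\pi n}$ in any dimension.

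If \eqref{tall} fails, some point $b$ of a $\delta$-net of the unit sphere of $\R^T$ satisfies $\|X_{UT}b\|\le C\delta\sqrt n$. The net has at most $(3/\delta)^{|T|}$ points, and each has probability at most $C^n\delta^{|U|}$. Summing over $U$ and $T$ gives at most $C^n\delta^{\e n}$.

If \eqref{wide} fails, some point $u$ of a $\delta$-net of the ball of radius $C_0$ in $\R^U$ satisfies $\|X_{UT}^tu-s\|\le C\delta\sqrt n$. Since $\|s\|\ge\sqrt{\e n}$, this forces $\|u\|\ge c\sqrt\e$ when $\delta$ is small. Each such point has probability at most $C_\e^n\delta^{|T|}$, and the net has at most $(3C_0/\delta)^{|U|}$ points. Summing over $U,T,s$ gives at most $C^n\delta^{\e n}$, where $C$ now depends on $\e$ and $C_0$. A small $\delta$ proves (iii).

Finally, let $T$ index the $\min(p,\lfloor n/2\rfloor)$ largest coordinates of $b$. Then $\|b_{T^c}\|\le C\|b\|_1/\sqrt n$. By \eqref{tall} with $\e=1/4$,
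\[
\delta\sqrt n\,\|b_T\|\le\|Xb\|+\|X\|\,\|b_{T^c}\|\le\|Xb\|+C\|b\|_1 .
\]
Since $|b|_x\le C\|b\|$, this proves (i). \qed

\begin{thebibliography}{99}

\bibitem{AZRM} Auddy, A., Zou, H., Rahnama Rad, K. and Maleki, A., Approximate leave-one-out cross validation for regression with $\ell_1$ regularizers. IEEE Trans. Inform. Theory 70 (2024).

\bibitem{BCRT} Barber, R. F., Cand\`es, E. J., Ramdas, A. and Tibshirani, R. J., Predictive inference with the jackknife+. Ann. Statist. 49 (2021), 486--507.

\bibitem{Bel23} Bellec, P. C., Out-of-sample error estimation for M-estimators with convex penalty. Inf. Inference 12 (2023).

\bibitem{Bel25} Bellec, P. C., Simultaneous analysis of approximate leave-one-out cross-validation and mean-field inference. Preprint (2025).

\bibitem{BE} Bousquet, O. and Elisseeff, A., Stability and generalization. J. Mach. Learn. Res. 2 (2002), 499--526.

\bibitem{CLC} Chetverikov, D., Liao, Z. and Chernozhukov, V., On cross-validated Lasso in high dimensions. Ann. Statist. 49 (2021), 1300--1317.

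\bibitem{CD} Chr\'etien, S. and Darses, S., Sparse recovery with unknown variance: a LASSO-type approach. arXiv:1101.0434.

\bibitem{CW} Craven, P. and Wahba, G., Smoothing noisy data with spline functions. Numer. Math. 31 (1979), 377--403.

\bibitem{DW} Devroye, L. and Wagner, T., Distribution-free inequalities for the deleted and holdout error estimates. IEEE Trans. Inform. Theory 25 (1979), 202--207.

\bibitem{Gor} Gordon, Y., On Milman's inequality and random subspaces which escape through a mesh in $\R^n$. Lecture Notes in Math. 1317, Springer (1988), 84--106.

\bibitem{HM} Homrighausen, D. and McDonald, D. J., Leave-one-out cross-validation is risk consistent for lasso. Mach. Learn. 97 (2014), 65--78.

\bibitem{KKV} Kale, S., Kumar, R. and Vassilvitskii, S., Cross-validation and mean-square stability. Innovations in Computer Science (2011).

\bibitem{Lei} Lei, J., Fast exact conformalization of the lasso using piecewise linear homotopy. Biometrika 106 (2019), 749--764.

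\bibitem{MM} Miolane, L. and Montanari, A., The distribution of the Lasso: uniform control over sparse balls and adaptive parameter tuning. Ann. Statist. 49 (2021), 2313--2335.

\bibitem{Mor} Moreau, J.-J., Proximit\'e et dualit\'e dans un espace hilbertien. Bull. Soc. Math. France 93 (1965), 273--299.

\bibitem{PRT} Patil, P., Rinaldo, A. and Tibshirani, R. J., Estimating functionals of the out-of-sample error distribution in high-dimensional ridge regression. AISTATS (2022).

\bibitem{PWRT} Patil, P., Wei, Y., Rinaldo, A. and Tibshirani, R. J., Uniform consistency of cross-validation estimators for high-dimensional ridge regression. AISTATS (2021).

\bibitem{RZM} Rahnama Rad, K., Zhou, W. and Maleki, A., Error bounds in estimating the out-of-sample prediction error using leave-one-out cross validation in high-dimensions. AISTATS (2020).

\bibitem{RV15} Rudelson, M. and Vershynin, R., Small ball probabilities for linear images of high-dimensional distributions. Int. Math. Res. Not. (2015), 9594--9617.

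\bibitem{RV16} Rudelson, M. and Vershynin, R., No-gaps delocalization for general random matrices. Geom. Funct. Anal. 26 (2016), 1716--1776.

\bibitem{Sid} \v{S}id\'ak, Z., Rectangular confidence regions for the means of multivariate normal distributions. J. Amer. Statist. Assoc. 62 (1967), 626--633.

\bibitem{SL} Steinberger, L. and Leeb, H., Conditional predictive inference for stable algorithms. Ann. Statist. 51 (2023), 290--311.

\bibitem{Stone} Stone, M., Cross-validatory choice and assessment of statistical predictions. J. Roy. Statist. Soc. Ser. B 36 (1974), 111--147.

\bibitem{Tib96} Tibshirani, R., Regression shrinkage and selection via the lasso. J. Roy. Statist. Soc. Ser. B 58 (1996), 267--288.

\bibitem{Tib13} Tibshirani, R. J., The lasso problem and uniqueness. Electron. J. Stat. 7 (2013), 1456--1490.

\bibitem{XCM} Xu, H., Caramanis, C. and Mannor, S., Sparse algorithms are not stable: a no-free-lunch theorem. IEEE Trans. Pattern Anal. Mach. Intell. 34 (2012), 187--193.

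\bibitem{ZARM} Zou, H., Auddy, A., Rahnama Rad, K. and Maleki, A., Theoretical analysis of leave-one-out cross validation for non-differentiable penalties under high-dimensional settings. Preprint (2024).

\end{thebibliography}

\end{document}
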